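\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumerate,fullpage}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\polylog}{\operatorname{polylog}}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\title{Fully dynamic 2-edge-connectivity in $\Ot(\log^{3/2} n)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that maintains an undirected graph under edge insertions and deletions and answers queries of the form `Are $u$ and $v$ joined by two edge-disjoint paths?'
Every operation takes $O(\log^{3/2} n\,(\log\log n)^{O(1)})$ amortized expected time.
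The best previously known update time was $O(\log^2 n\,(\log\log n)^2)$.
The algorithm is a hierarchy of $O(\log n)$ sparsifiers, each built on a decremental connectivity structure that spends only $(\log\log n)^{O(1)}$ time per edge.
\end{abstract}

\section{Introduction}

A \emph{bridge} is an edge that lies on no cycle, and two vertices are \emph{2-edge-connected} if they are connected and no bridge separates them.
In the \emph{fully dynamic 2-edge-connectivity} problem, edges are inserted and deleted one at a time, and between the updates we must tell whether two given vertices are 2-edge-connected.

For plain connectivity, the randomized update time has long been within $(\log\log n)^{O(1)}$ factors of the $\Omega(\log n)$ lower bound.
For 2-edge-connectivity, a gap of a factor $\log n$ has remained.
We reduce it to roughly $\sqrt{\log n}$.
Throughout the paper $\Ot(\cdot)$ hides factors $(\log\log n)^{O(1)}$, and never a factor of $\log n$.

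\subsection{Prior work}
Frederickson~\cite{Fred} and Eppstein et al.~\cite{EGIN} brought the update time for 2-edge-connectivity down to $O(\sqrt n)$.
Henzinger and King~\cite{HK2} obtained $O(\log^5 n)$ amortized time using randomization, and Holm, de Lichtenberg and Thorup~\cite{HDT} obtained $O(\log^4 n)$ deterministically.
This was improved to $\Ot(\log^3 n)$ by Thorup~\cite{T00}, and then to $O(\log^2 n(\log\log n)^2)$ by Holm, Rotenberg and Thorup~\cite{HRT}.
We are not aware of a better bound, even for randomized algorithms.
Recent work gives $\Ot(\log^2 n)$ amortized time for biconnectivity~\cite{HNRS} and polylogarithmic worst-case time for 2-edge-connectivity~\cite{MPY}.

For connectivity, Huang et al.~\cite{HHKPT}, following~\cite{T00}, achieve $O(\log n(\log\log n)^2)$ amortized expected time.
The $\Omega(\log n)$ lower bound of P\u{a}tra\c{s}cu and Demaine~\cite{PD} applies to both problems.

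That lower bound needs insertions.
If edges are only deleted, connectivity takes linear total time in trees~\cite{ASS} and, as shown by \L{}\k{a}cki and Sankowski~\cite{LS}, in planar graphs.
They conjectured that $o(\log n)$ time per deletion is possible in all graphs.
Aamand et al.~\cite{AKL}, improving on Thorup~\cite{T99}, gave a Monte Carlo algorithm with $O(m+n\log^7 n)$ total time, which confirms this for graphs that are not too sparse.

\subsection{Our results}

\begin{theorem}\label{thm:main}
There is a Monte Carlo algorithm that maintains an initially empty simple graph on $n$ vertices under edge insertions, edge deletions and 2-edge-connectivity queries.
It processes any fixed sequence of $t$ operations in $\Ot((n+t)\log^{3/2} n)$ expected time, and each answer is correct with high probability.
If the queried vertices are connected but not 2-edge-connected, it returns a bridge that separates them.
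\end{theorem}

The gain in update time has a price.
The structure of~\cite{HRT} is deterministic and answers queries in $O(\log n/\log\log n)$ worst-case time.
Ours is randomized, and a query has the same amortized cost as an update.

The algorithms of~\cite{HDT,T00,HRT} raise each edge through $\log n$ levels and pay for a dynamic tree operation at every step.
We take a different route, and use $O(\log n)$ contractions of the graph with geometrically decreasing sizes.
To pass from one to the next, we colour the edges at random with $O(1)$ colours.
An edge whose endpoints stay connected without its colour class is not a bridge and can be contracted.
We show that the remaining edges have few independent cycles, so most of them lie on paths or pendant trees and can be contracted as well.

Between two rebuilds of a level, the colour tests are decremental connectivity problems.
To gain anything we must solve them in $o(\log n)$ time per edge, on a graph whose vertices are components of another changing graph.
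Theorem~\ref{thm:conn} does this in $\Ot(1)$ time per edge, and in particular confirms the conjecture of~\cite{LS} for randomized algorithms.

Finally, every level must describe its vertices to the next one.
The descriptions get longer from level to level, so once every $\sqrt{\log n}$ levels we replace them by short ones obtained from~\cite{HHKPT}.
This is the source of the exponent $3/2$.

Several ingredients are borrowed.
Hierarchies of periodically rebuilt sparsifiers appear, for example, in~\cite{JS,MPY}.
Our contraction rule is a simple case of the linkedness condition of~\cite{CDK}.
Random subgraphs are used to avoid faults in~\cite{DK}, and our analysis of the colours is in the spirit of the sampling lemma of~\cite{KKT}.
Section~\ref{sec:dense} adapts the layered sampling certificate of~\cite{AKL}, and combines it with the XOR technique~\cite{AGM,KKM} and packed sorting~\cite{AH}.
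We also use Euler tours~\cite{HK}, Even--Shiloach trees~\cite{ES} and ball growing~\cite{Aw}.
The plan of treating polylogarithmic pieces separately and running a slow algorithm on a small skeleton follows~\cite{LS}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} describes how we represent changing partitions.
Section~\ref{sec:dense} solves decremental connectivity when there are few vertices, and Section~\ref{sec:general} removes this restriction.
Section~\ref{sec:square} builds the hierarchy, which at first gives $\Ot(\log^2 n)$ time.
Section~\ref{sec:final} speeds it up and proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We use the word RAM with $\Theta(\log n)$-bit words and assume that $n$ is large.
\emph{With high probability} (whp) means with probability $1-n^{-c}$ for any chosen constant $c$.
Every structure below receives polynomially many updates, and its input never depends on its own random bits.
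We analyse the executions in which all whp statements hold.
Restarting when a polynomial time limit is exceeded makes the contribution of the other executions to the expected time negligible.

We use two published structures.
The first~\cite{HDT} maintains connectivity and a minimum spanning forest of a fully dynamic graph of size $s$ in $O(\log^4 s)$ amortized time.
The second~\cite{HHKPT} maintains a spanning forest in $\Ot(\log n)$ amortized expected time, changing $O(1)$ forest edges per update.

We often use the \emph{smaller-half argument}.
Suppose that sets of size at most $s$ are split and lose elements, and that $I$ elements are inserted in total.
Then the sizes of the smaller parts sum to $O(I\log s)$, as the potential $\sum_X |X|\log|X|$ shows.

\begin{definition}
A \emph{stream} maintains a successor permutation on a set of \emph{nodes}, some of which are \emph{points}.
Every cycle contains a point, and the point sets of the cycles are called \emph{classes}.
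A \emph{swap} exchanges the successors of two nodes.
The stream is a sequence of \emph{events} of three kinds:
\begin{enumerate}[(i)]
\item insertion of a node after a given node, or of a point as a new cycle;
\item removal of a node that is not a point;
\item a batch of swaps, after which either the classes are unchanged or one class has split in two. In the latter case the event names a point of each part.
\end{enumerate}
The \emph{length} of a stream is its total number of \emph{steps}, that is, insertions, removals and swaps.
\end{definition}

We identify a stream $\A$ with its current partition into classes.
Let $E$ be a set of edges between points.
The \emph{quotient} $E/\A$ is the multigraph formed by these edges on the classes, and $\A\vee E$ is the partition of the points given by its components.
An edge insertion is \emph{safe} if both endpoints lie in one class of $\A$.
Unless stated otherwise, an \emph{update} is an event, a safe insertion or an edge deletion.
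An update never merges classes of $\A\vee E$, and it splits at most one.
We write $\Lambda$ for the length of the input stream and $M$ for the number of edges ever inserted.

To \emph{maintain} a partition $\B$ coarser than $\A$ means to maintain a set of \emph{links}.
These are pairs of points that form a forest on the classes of $\A$, whose trees are the classes of $\B$.

\begin{lemma}\label{lem:links}
If $\A\vee E$ is maintained with $k$ link changes, then we obtain a stream for it that consists of the steps of $\A$ and $O(k)$ further steps.
\end{lemma}
\begin{proof}
We \emph{attach} a private node to a point $p$ by inserting it just before $p$.
The steps of $\A$ concern only the successors of its own nodes.
Hence, if we execute them unchanged, the nodes attached to $p$ stay in front of $p$.

For each link we attach a node to both of its points and swap these two nodes.
Such swaps are disjoint and commute with the steps of $\A$.
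A swap between different cycles merges them, so the resulting cycles are the classes of $\A\vee E$.

After an update we insert the nodes of the new links, emit one batch with the swaps of $\A$ and those of the changed links, and remove the nodes of the old links.
The number of links tells whether a class has split.
If it has, the points named by the event, or the endpoints of the deleted edge, lie in different parts.
\end{proof}

The same holds for any maintained partition that changes by one known split at a time.
Structures can therefore be \emph{chained}, each reading the stream of the previous one.
The union of their links maintains the last partition.
When a chain simulates one update by several internal ones, we output only the net change of this union.
Each structure keeps its own copy of its input, so it can inspect an event before passing it on.

\begin{lemma}\label{lem:tours}
Suppose that $I$ weighted \emph{items}, of $O(1)$ kinds, are attached to points and detached over time.
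With $\Ot(\Lambda+I)$ total update time, we can find the class of a point and the total weight of its items of a given kind in $\Ot(1)$ time, and list these items in $\Ot(1)$ time each.
\end{lemma}
\begin{proof}
Items are private nodes.
Let $w=\lceil\log n\rceil$.
We cut every cycle into \emph{chunks} of at most $w$ consecutive nodes, so that any two neighbouring chunks together have more than $w$ nodes.
A chunk is a balanced tree with subtree counts and weights, and it points to the record of its class.
The record holds the totals and, for each kind, a list of the chunks that contain such items.

A step cuts and relinks $O(1)$ chunks, and small neighbours are merged at the end of the event.
After a split we walk along both cycles in parallel, chunk by chunk, and give a new record to the one that ends first.
Apart from the chunks cut in this event, this costs $\Ot(1+z/w)$, where $z$ is the number of nodes in the shorter cycle.
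By the smaller-half argument, $\sum z=O((\Lambda+I)\log n)$.
\end{proof}

\begin{lemma}\label{lem:slow}
The partition $\A\vee E$ can be maintained in $\Ot(\Lambda)+O(M\log^5 n)$ time with $O(M)$ link changes.
An inserted edge only needs to have both endpoints in one class of $\A\vee E$.
If the edges come in bundles of size $\polylog n$ and no class meets two bundles, the time is $\Ot(\Lambda+M)$.
\end{lemma}
\begin{proof}
We store the quotient in the structure of~\cite{HDT}, one copy per bundle, and weight the edges by their insertion time.
When a class splits, we move the endpoints of the part that has fewer of them to a new vertex.
The links are the edges of the minimum spanning forest at the end of each update.
An edge leaves this forest only when it is deleted.
\end{proof}

\section{$\Ot(1)$ time per edge for graphs with few vertices}\label{sec:dense}

In this section some classes are designated as \emph{units}, and both endpoints of every edge always lie in units.
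A class may be declared a unit at any time, and may stop being one when it has no incident edge.
When a unit splits, either part may be a unit.
Let $\mu$ be the number of declarations plus the number of splits into two units.

\begin{lemma}\label{lem:dense}
There is a constant $a$ such that $\A\vee E$ can be maintained in $\Ot(\Lambda+M+\mu\log^a n)$ expected time with $O(M)$ link changes.
The algorithm declares $O(M/\log n+\mu\log^a n)$ edges \emph{explicit} in expectation.
The endpoints of every other edge are connected in the quotient by explicit edges.
\end{lemma}
\begin{proof}
Choose $\ell=O(\log n)$ so that $2^\ell$ exceeds the number of units, and let $q=1/\polylog n$ be fixed below.
An inserted edge joins each of the samples $S_0,\dots,S_{\ell-1}$ independently with probability $q$.
We define partitions $Q_i$ of the units and edge sets $U_i$, starting with singletons and with $U_0=E$.
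\begin{itemize}
\item A part of $Q_i$ is \emph{closed} if no edge of $S_i\cap U_i$ leaves it.
\item $Q_{i+1}$ is obtained from $Q_i$ by merging parts along the edges of $S_i\cap U_i$.
\item $U_{i+1}$ consists of the edges of $U_i$ that have not left a closed part of $Q_i$, after this or any earlier update.
\end{itemize}
Inserted edges are loops, so parts never merge over time.
An edge is explicit once it is sampled or leaves a closed part.

Both $Q_i$ and $U_i$ are independent of $S_i$.
Hence, whp, at most $\delta=O(q^{-1}\log n)$ edges of $U_i$ leave any closed part of $Q_i$.

Next we show by induction that a part of $Q_i$ that is left by an edge of $U_i$ has at least $2^i$ units.
Let $f\in U_{i+1}$ leave a part $C'$ of $Q_{i+1}$.
The part $C\subseteq C'$ of $Q_i$ that $f$ leaves is not closed, so an edge of $S_i\cap U_i$ joins it to a second part of $Q_i$ inside $C'$.
Both of these parts have at least $2^i$ units, which proves the claim.
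Thus no edge of $U_\ell$ leaves a part of $Q_\ell$.
Every non-explicit edge belongs to $U_\ell$, so its endpoints are connected by sampled edges.

\emph{Zones.}
After an update we process $i=0,1,\dots$ in order.
We keep the units partitioned into \emph{zones}, so that no non-explicit edge joins two zones.
A declared unit forms a new zone, and the parts of a split unit stay in its zone.
Whenever a closed part $C$ is a proper subset of its zone $Z$, we find the non-explicit edges between $C$ and $Z\setminus C$ and make $C$ a separate zone.
These edges belong to $U_i$, so there are at most $\delta$ of them.
Zones split at most $\mu$ times.

Every part of $Q_i$ does lie within one zone when we reach it.
Indeed, let $C$ be a closed part of some $Q_{i'}$ that was separated earlier.
No edge of $S_h\cap U_h$ with $h<i$ leaves $C$.
For $h<i'$ this is because $C$ was a part of $Q_{i'}$, for $h=i'$ because it was closed, and for $h>i'$ by the definition of $U_h$.
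Edges inserted since then were loops.

For each $i$ we store the graph that defines $Q_i$ in the structure of~\cite{HDT}.
Each part lists its units and the sampled edges of $U_i$ that leave it, and counts those in $S_i$.
Each zone lists its parts in every $Q_i$.
When a unit, part or zone splits, we move the smaller side.
All of this concerns only units and sampled edges, and costs $O(\log^{a_0}n)$ for each of them, where $a_0\ge5$ is an absolute constant.
We put $q=\log^{-a_0-2}n$.

\emph{Finding the edges.}
We attach the endpoints of non-explicit edges as items in Lemma~\ref{lem:tours}.
Each edge has a random \emph{label} from a range of size $D=\Theta(\delta^2\log n)$ and a random $\Theta(\log n)$-bit \emph{hash}.
A chunk stores the XOR of its hashes and the packed sequence of its labels.
This sequence occupies $\Ot(1)$ words, so it can be kept at every node of the chunk's tree.

To separate $C$ from $Z\setminus C$, we walk through the chunks of both sides in parallel until one side $X$ is exhausted.
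Let $k$ be its number of chunks.
The wanted edges are those with exactly one endpoint in $X$.
We proceed in three steps.
\begin{enumerate}[(1)]
\item Find the labels that occur an odd number of times in $X$.
\item Test every endpoint in $X$ that carries such a label.
\item Compare the XOR of the hashes of the edges found with the XOR of all hashes in $X$. If they differ, test every endpoint in $X$.
\end{enumerate}
The result is correct whp.

For steps (1) and (2) we take $D$ chunks at a time, extend each label by its position among them, and radix sort.
A pass divides packed sequences according to one bit of the label.
With lookup tables of size $o(n)$, built once, it handles $\Omega(\log n)$ bits in constant time.
There are $O(\log\log n)$ passes, so sorting takes $\Ot(k+D)$ time in total.

Every odd label is the label of a wanted edge, so step (2) tests $O(\delta+kw\delta/D)=O(\delta+k)$ endpoints in expectation.
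The full test in step (3) is needed only if two wanted edges share a label, which has probability $O(1/\log n)$.
The expected cost is therefore $\Ot(k+D)$.

To sum these costs, regard each class that is not a unit as a zone of its own.
Give a zone the weight $(\text{number of nodes})/w+(\text{number of units})$.
Then $k$ is at most a constant times the smaller of the two weights.
The smaller-half argument gives $\sum k=O(\Lambda+M+\mu\log n)$.

Finally, the links come from Lemma~\ref{lem:slow} applied to the explicit edges.
A newly found edge is inserted there just before the update that exposed it, when its endpoints are still connected.
The expected number of explicit edges is at most $\ell qM+\delta\mu$, and the bounds follow for a suitable $a$.
\end{proof}

\section{$\Ot(1)$ time per edge for general graphs}\label{sec:general}

We now mark a few points and connect everything else to them.
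A class is \emph{anchored} if it contains a mark.
In the next two lemmas, a mark may be added only to a class that is already anchored or that contains no token or edge endpoint.
We write $\mu$ for the number of marks.
Whenever we use Lemma~\ref{lem:dense}, the units are the anchored classes, so its parameter is at most $\mu$.

\begin{lemma}\label{lem:groups}
Consider disjoint \emph{groups} of at most $s=\polylog n$ \emph{tokens}, each token placed at a point.
A group may be created with all its tokens in one class of $\A$, may lose a token, and may be split in two, with the smaller part listed.
Assume that an unanchored class never contains tokens of two groups.
Let $\B$ be obtained from $\A$ by merging classes that meet a common group.
Then $\B$ can be maintained in $\Ot(\Lambda+I+\mu\log^a n)$ expected time with $\Ot(I)$ expected link changes, where $I$ is the number of tokens created.
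\end{lemma}
\begin{proof}
Let $R=\lceil\log s\rceil$.
Give each token an independent rank in $\{0,\dots,R\}$ that is at least $i$ with probability $2^{-i}$.
A token is anchored if its class is.
The \emph{heads} of a group are its anchored tokens of maximum rank.
We chain structures $D_R,D_{R-1},\dots,D_0$ of Lemma~\ref{lem:dense}, in this order.
If the heads of a group have rank $r$, then $D_r$ holds an edge from each head to every other anchored token of the group.

The set of anchored tokens in a group only shrinks or splits.
If the maximum rank of a resulting set is unchanged, it needs no new edges.
Otherwise its new edges go to a later structure of the chain, and their insertion is safe while the old edges are present.
So we first insert the new edges, then delete the obsolete ones, and only then pass on the event of $\A$, if there is one.
In this way all endpoints stay anchored.

Fix a token $x$ and a rank $i$.
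Edges from $x$ to heads of rank $i$ are inserted at one moment only.
Order the tokens by the time at which they stop being anchored members of the group of $x$, latest first.
This order is independent of the ranks.
For $i<R$, the heads in question precede the first token of rank above $i$, so their expected number is at most $1$.
For $i=R$ it is at most $s2^{-R}\le1$.
Hence $\Ot(I)$ edges are inserted in expectation.

The chain connects all anchored tokens of a group, and its links touch only anchored classes.
For the remaining tokens we keep, for each group, a list with one token from every unanchored class that it meets, and one anchored token if there is any.
Consecutive tokens of the list are linked.
By assumption, the links still form a forest.

A token is handled when it becomes unanchored, and when it is on the smaller side of a split of its group or of its unanchored class.
This happens $\Ot(1)$ times, and each time it changes $O(1)$ of these links.
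\end{proof}

\begin{lemma}\label{lem:layer}
Assume that every edge always has an endpoint in an anchored class, and that every unanchored class contains $\polylog n$ endpoints.
Then $\A\vee E$ can be maintained in $\Ot(\Lambda+M+\mu\log^a n)$ expected time with $\Ot(M)$ expected link changes.
\end{lemma}
\begin{proof}
Edges with two anchored endpoints are stored in the structure of Lemma~\ref{lem:dense}, and a structure of Lemma~\ref{lem:groups} is chained after it.
Each unanchored class $x$ has a group with tokens at both endpoints of every edge incident to $x$.
The tokens outside $x$ are anchored, so the assumption of Lemma~\ref{lem:groups} holds.

When $x$ is about to split off an anchored class, we create its group.
This is allowed, because its edges are still in the first structure.
We then delete these edges from the first structure and pass on the event.
When an unanchored class splits, we pass on the event and then split the group.
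When an edge of a group is deleted, we delete its two tokens.
\end{proof}

From now on, every point is an endpoint of at most one edge.
A point is \emph{active} while its edge is present.
Let $s=c\log^{a+1}n$ for a large constant $c$.
We call the input \emph{tame} if edges are inserted only in two ways: singly into a class with more than $s$ active points, or as a batch into a class with no active point.

\begin{lemma}\label{lem:tame}
For a tame input, $\A\vee E$ can be maintained in $\Ot(\Lambda+M)$ expected time with $\Ot(M)$ expected link changes.
\end{lemma}
\begin{proof}
We chain $\lceil5\log\log n\rceil$ \emph{stages}.
The first one receives $\A$ and $E$.
Each stage \emph{defers} at most half of its edges, which are safely inserted into the next stage.
Its output partition, joined with the deferred edges, equals its input partition joined with all its edges.
The at most $M/\log^5 n$ edges deferred by the last stage go to Lemma~\ref{lem:slow}.
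It remains to describe one stage.
The word `active' keeps referring to $E$.

\emph{Marks.}
The stage marks each point with probability $\log^{-a}n$ when the point becomes active.
Let $H$ be the quotient of the stage, including the edges that it has deferred.
It is independent of these marks.
So, whp, every ball in $H$ with more than $s$ active points contains a mark.
By tameness, a mark is then added only to an anchored class, or to a class that had no active point before the current batch.

\emph{Layers.}
Let $\rho=\lceil\log_{3/2}s\rceil+3$.
We maintain the distance in $H$ from every class to the nearest anchored class, capped at $\rho$.
For classes with an incident edge, distances only grow.
Following~\cite{ES}, each unanchored class counts its edges to classes of smaller distance.
When the count is zero, it increases its distance and rescans its edges.
The parts of a split class inherit its distance, and we recompute the counts by scanning the part that has just become unanchored, or the smaller part of an unanchored class.
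All this takes $\Ot(\Lambda+M)$ time.

The \emph{layer} of an edge is one plus the smaller distance of its endpoints.
We chain $\rho$ structures of Lemma~\ref{lem:layer}, and the $d$-th one holds the edges of layer $d$.
Let $P_d$ be its output, and let $P_0$ be the input of the stage.
Classes at distance at most $d$ are anchored in $P_d$, and every unanchored class of $P_d$ is a single class of $P_0$.
A deletion or a split is processed in this order:
\begin{enumerate}[(1)]
\item compute the new distances;
\item insert each edge whose layer has grown into its new layer, if that is at most $\rho$;
\item delete the old copies, and the deleted edge, in order of decreasing layer;
\item pass on the event, if there is one.
\end{enumerate}
The insertions are safe, because the old copies are in earlier structures.
We must check that every copy in layer $d$ always has an endpoint that is anchored in $P_{d-1}$.
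Until step (2) is complete, the old shortest paths show this.
Afterwards, a copy that stays is served by a new shortest path.
A copy that is still to be deleted is served by an old shortest path, whose edges are in lower layers and have not yet been removed.

\emph{Pieces.}
Edges far from the marks are in no layer.
We cover them by \emph{carving} pieces, and the parts of a carved class remain carved.
Our invariant is that every uncarved class with an active point has distance below $\rho$.

Suppose that a class violates it after step (1).
We grow a ball around this class in the subgraph of $H$ induced by the uncarved classes.
We stop as soon as the number of edges leaving the ball in that subgraph is at most half the number of edges inside it.
Until then, the number of edges inside is at least $(3/2)^{r-1}$ at radius $r\ge1$.
The ball of radius $\rho-1$ has no mark, and hence at most $s$ active points, so we stop before that radius.
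The ball becomes a \emph{piece}, and these leaving edges are deferred.
Each edge is inside at most one piece, so at most half of the edges are deferred.
Carving changes neither $H$ nor the layers.

Every edge that is not deferred now lies in a layer or inside a piece.
We track the components of each piece as in Lemma~\ref{lem:slow}, in $\Ot(1)$ time per point, and find the smaller side of a split by parallel search.
Each component has a group with a token at each of its active points.
These groups are stored in a structure of Lemma~\ref{lem:groups} that reads $P_\rho$, and its output is the output of the stage.
A group is split after the update that divides its component has been passed on.
A token is deleted when its point stops being active.

We create the groups and defer the edges before step (2).
At that moment the invariant guarantees that all edges involved are still in the layers, so both actions are safe.

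A class of $P_0$ can meet two groups only if it is the class being split and was uncarved before the update.
The edges of its old shortest path do not change their layers, so it stays anchored in $P_\rho$ until step (4).
Thus the assumption of Lemma~\ref{lem:groups} holds.

A class that receives a batch has no edges and no tokens.
We declare it uncarved, draw its marks, and carve it alone if it has none.
Hence every point gets at most one token.

The stage consists of $\Ot(1)$ structures, each with $\Ot(M)$ edges or tokens, and it has $O(M/\log^a n)$ marks in expectation.
All streams have expected length $\Lambda+\Ot(M)$, and the lemma follows.
\end{proof}

In our application, many new edges may appear inside a class that has only a few old ones, so the input need not be tame.
The next theorem deals with this.

\begin{theorem}\label{thm:conn}
If every point is an endpoint of at most one edge, then $\A\vee E$ can be maintained in $\Ot(\Lambda+M)$ expected time with $\Ot(M)$ expected link changes.
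\end{theorem}
\begin{proof}
We chain three structures: the bundled version of Lemma~\ref{lem:slow} with output $\A'$, the structure of Lemma~\ref{lem:tame}, and the general version of Lemma~\ref{lem:slow}.
The word `active' refers to the edges of the middle structure.

A class of $\A$ is \emph{large} if it has more than $s$ active points.
Every other class belongs to a \emph{family}.
A class that is new, or has just stopped being large, starts a family and records its active points.
Parts of a class in a family stay in that family.
An edge inserted into a large class goes to the middle structure.
Any other edge goes to the bundle of its family.

When a bundle has received $s\log^5 n$ edges, we dissolve the family in three steps.
\begin{enumerate}[(1)]
\item Each of the at most $s$ edges with an active endpoint in the family is inserted into the last structure and deleted from the middle one.
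\item The edges of the bundle are inserted into the middle structure, in one batch for each class of $\A'$. They are loops in $\A'$, and these classes have no active points.
\item The edges of the bundle are deleted from the first structure.
\end{enumerate}
Each class of the family is now large or starts a new family.
Classes without active points do so when they are next touched.

The input of the middle structure is tame, and the last structure receives at most $M/\log^5 n$ edges.
\end{proof}

For ordinary decremental connectivity, take the half-edges as points.
Start with a single class, insert all edges, and split the class into the vertices.
Theorem~\ref{thm:conn} then gives $\Ot(m+n)$ expected total time, and Lemma~\ref{lem:tours} answers queries in $\Ot(1)$ time.

\section{$\Ot(\log^2 n)$ time algorithm}\label{sec:square}

We first show how to find a small superset of the bridges, and then how to contract most edges.

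\begin{lemma}\label{lem:filter}
In $\Ot(\Lambda+M)$ expected time we can report edges so that, after every update, each bridge of $E/\A$ has been reported.
With $O(M/\log n)$ exceptions in expectation, the endpoints of an edge are in different classes when it is reported.
\end{lemma}
\begin{proof}
An edge is \emph{live} until it is deleted or discarded.
Let $\sigma=\log^{a+1}n$.
A class becomes a unit when it has $2\sigma$ endpoints of live edges.
A unit, or a part of a unit, loses this status when it has fewer than $\sigma$.
A live edge that joins a non-unit to another class is reported and discarded.
We find such edges by scanning a class that loses its status, or the smaller part of a split non-unit.

Live edges with both endpoints in units are kept in the structure of Lemma~\ref{lem:dense}.
They are loops when they enter it, and we remove them before passing on an event that would put an endpoint in a non-unit.
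We also report all its explicit edges, but leave them live.
An unreported edge is then a loop or lies on a cycle of the quotient.

Let $z_C$ be the number of live endpoints in a class $C$.
The sum of $\max(0,z_C-\sigma)$ over non-units grows only through insertions, and drops by $\sigma$ at a declaration.
So there are $O(M/\sigma)$ declarations, and Lemma~\ref{lem:dense} receives $O(M)$ edges.
The sum of $z_C-\sigma/2$ over units shows that there are $O(M/\sigma)$ splits into two units.
Thus $\mu=O(M/\sigma)$, and the bounds follow.
\end{proof}

\begin{lemma}\label{lem:sparsifier}
Let $\Z$ be a stream and $E$ an edge set as in Theorem~\ref{thm:conn}, and suppose that $T$ points are declared \emph{terminals} over time.
In $\Ot(\Lambda+M+T)$ expected time we can declare edges \emph{kept} and maintain $\Z'=\Z\vee(E\setminus K)$, where $K$ is the set of kept edges, so that the following holds.
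\begin{enumerate}[(a)]
\item At most $M/4+2T$ edges are kept in expectation, and there are $\Ot(M)$ expected link changes.
\item A kept edge is announced while its endpoints are in one class of $\Z'$.
\item For every cut of $E/\Z$ with at most one edge, $K/\Z'$ has a cut with no more edges that puts every terminal on the same side.
\end{enumerate}
\end{lemma}
\begin{proof}
Give every edge one of $k=2520$ colours at random, and let $E_i$ be the edges of colour $i$.
For each $i$ we maintain $\Z\vee(E\setminus E_i)$ by Theorem~\ref{thm:conn}, and run Lemma~\ref{lem:filter} on this stream with the edges $E_i$.
The reported edges are \emph{suspects}, and $U$ denotes the set of present suspects.
Every bridge of $E/\Z$ is a suspect.

We also maintain $\Y=\Z\vee(E\setminus U)$ and $\Z'$ by Theorem~\ref{thm:conn}.
An update is first applied to $\Y$, and then the new suspects are removed from $E\setminus U$ one at a time.
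A suspect is \emph{cyclic} if its removal does not split a class of $\Y$.
Only suspects will be kept.
Each is announced before we delete it from the structure for $\Z'$, which gives (b).

\emph{Few suspects are cyclic.}
For the analysis, let $t=35$ and let $R_1,\dots,R_t$ be independent samples of the edges at rate $1/k$, with union $R$.
Consider a cyclic suspect $f$ that is not an exception of Lemma~\ref{lem:filter}, at the moment it is reported.
There are three cases.

In the first case $f\in R$.
This accounts for at most $|R|$ edges.

In the second case $f\notin R$, and its endpoints are separated in $\Z\vee(E\setminus(R\cup\{f\}))$.
Let $\Theta$ be the number of classes of $\Z\vee(E\setminus(U\cup R))$ minus the number of classes of $\Y$.
Removing $f$ increases $\Theta$ by one.
An event or the removal of an edge outside $R$ cannot decrease $\Theta$, because if it splits a class of $\Y$, it also splits a class of the finer partition.
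The removal of an edge of $R$ decreases $\Theta$ by at most one, and always $\Theta\le|R\cap(E\setminus U)|$.
So this case also accounts for at most $|R|$ edges.

In the third case the endpoints of $f$ are not separated in $\Z\vee(E\setminus(R\cup\{f\}))$.
Let $R_0$ be the set of the other edges with the colour of $f$.
For $0\le h\le t$, let $\theta_h$ be the first time at which the endpoints of $f$ are separated in $\Z\vee(E\setminus(R_h\cup\{f\}))$.
Once separated they remain so, and therefore $\theta_0$ is strictly smaller than all other $\theta_h$.
The $\theta_h$ are independent and identically distributed, so this has probability at most $1/(t+1)$.

The expected number of cyclic suspects is thus at most
\[
\Bigl(\frac{2t}{k}+\frac1{t+1}+O\Bigl(\frac1{\log n}\Bigr)\Bigr)M=\Bigl(\frac1{18}+o(1)\Bigr)M .
\]

\emph{Choosing the kept edges.}
The suspects that are not kept will form a rooted forest on the classes of $\Y$.
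Some forest edges are \emph{loaded}.
The \emph{load} of a class is the number of its endpoints of kept edges, plus twice the number of its terminals, plus the number of loaded edges to its children.
Our invariant is that a non-root has load at most $1$, and that its parent edge is loaded if its load is $1$.
Loads and parent edges are available through Lemma~\ref{lem:tours}.
Let $\Phi$ be the sum of $\max(0,\mathrm{load}-3)$ over the roots.

A cyclic suspect is kept.
Like a new terminal, it adds two units of load to a class, and we add them one at a time.
\begin{itemize}
\item At a root, a unit raises $\Phi$ by at most one.
\item If a non-root reaches load $1$ and its parent edge is not loaded, we load that edge, which adds a unit at the parent.
\item If a non-root reaches load $2$, we keep its parent edge, which was already loaded. The class becomes a root of load $3$, and the load of its former parent is unchanged.
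\end{itemize}
An edge is loaded at most once, so this takes $\Ot(M+T)$ time in total.

A non-cyclic suspect $f$ splits a class into two parts joined by $f$.
If the class was not a root, the part without the parent edge becomes a child of the other part.
If it was a root and some part has load at most $1$, that part becomes the child.
In both cases $f$ is loaded if the child has load $1$, and $\Phi$ is unchanged.
Otherwise we keep $f$ and both parts become roots.
Their loads change from $x,y\ge2$ to $x+1$ and $y+1$, so $\Phi$ drops by one.

Any other split of a class of $\Y$, or a deletion of a suspect, only detaches subtrees and divides or lowers loads.
It preserves the invariant and does not increase $\Phi$.
Hence each of the initial units of load causes at most one kept edge, either directly or through $\Phi$.
The number of kept edges is at most three times the number of cyclic suspects plus $2T$, which proves (a).

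\emph{Cuts.}
The graph $K/\Z'$ is obtained from $E/\Z$ by contracting the edges that are not kept.
So a cut that is empty or consists of a kept edge survives.
Otherwise the cut consists of a bridge $g$ that is not kept.
Then $g$ is a suspect, the cut is also a cut of $U/\Y$, and $g$ is the parent edge of a subtree $X$ of the forest.
By the invariant, $X$ contains no terminal and at most one endpoint of a kept edge.
All of $X$ lies on one side of the cut.
Moving it to the other side leaves a cut that is empty or consists of one kept edge, which proves (c).
\end{proof}

\paragraph{The hierarchy.}
Let $G$ be the dynamic graph.
We work in phases of $\tau_0=2^h$ operations, where $\tau_0$ is the least power of two that is at least $n+|E(G)|$ at the start of the phase.
Every edge has two points of its own, located at its end vertices.
Every query creates two points, located at the queried vertices.

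We maintain edge sets $E(G)=K_0\supseteq K_1\supseteq\dots\supseteq K_{h+1}$.
Let $\Z_j$ group points by the components of $G-K_j$, and let $G_j$ be $G$ with all edges outside $K_j$ contracted.
\emph{Level $j$}, for $0\le j\le h$, is a structure of Lemma~\ref{lem:sparsifier} that reads $\Z_j$.
It is restarted every $\tau_j=\tau_0/2^j$ operations, after the levels with smaller indices.

Edges inserted into $G$ since the last restart of level $j$ are \emph{special} at that level.
Its terminals are the points created by these insertions and by the queries since that restart.
Its edge set consists of the other edges of $K_j$.
The set $K_{j+1}$ consists of the present kept edges and special edges of level $j$.
Thus the output $\Z'$ of level $j$ is $\Z_{j+1}$.
Between two restarts of level $j+1$, a non-special edge enters it only by being kept at level $j$, and this insertion is safe by (b).

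\begin{lemma}\label{lem:hier}
Between two restarts, level $j$ receives at most $20\tau_j$ edges in expectation.
Given the streams $\Z_j$, a query is answered correctly in $\Ot(1)$ additional expected time.
\end{lemma}
\begin{proof}
The bound holds for $j=0$.
Between two restarts, level $j$ has at most $2\tau_j$ terminals and $\tau_j$ special edges.
By (a) and induction, the expected number of edges that are in $K_{j+1}$ during this period is at most $5\tau_j+4\tau_j+\tau_j=20\tau_{j+1}$.

The two query points are terminals at every level.
Take a cut of $G_j$ with at most one edge that separates them.
Its special edges are determined by the sides of the terminals, and (c) applies to its other edges.
So $G_{j+1}$ has such a cut with no more edges.
Conversely, every cut of $G_{j+1}$ is a cut of $G_j$.
It therefore suffices to search $G_{h+1}$, which has $O(1)$ edges in expectation.
A separating bridge found there is a separating bridge of $G$.
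\end{proof}

It remains to supply the streams.
Level $j$ only needs its terminals and the endpoints of the edges of $K_j$, and we call these points \emph{required}.

Given a stream and a growing set of \emph{selected} nodes, its \emph{restriction} has the selected nodes as its points, in the same cyclic order.
For a node $p$, let $p^*$ be the last selected node at or before $p$ on its cycle.
A swap of $p$ and $q$ induces the swap of $p^*$ and $q^*$ if these exist and differ, and otherwise changes nothing.
A newly selected node is inserted after its selected predecessor, or as a new cycle.
A selected node that is removed is split off as a singleton.
A split remains a split if both parts contain selected nodes.
So the restriction is a stream with \emph{at most one} swap for each original swap, plus $O(1)$ steps per selected node.

When a level is restarted, we begin its stream with a single cycle that lists all current classes one after another.
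We insert the initial edges, which is then safe, and split off each class by one swap.

\begin{lemma}\label{lem:forest}
For any $j$, the stream $\Z_j$ on the required points can be produced in $\Ot(\tau_0\log n)$ expected time per phase.
Its expected total length in a phase is $O(\tau_0)$.
\end{lemma}
\begin{proof}
We store $G-K_j$ in the structure of~\cite{HHKPT}.
We represent each vertex by a cycle that holds its points, and use the spanning forest edges as links, as in Lemma~\ref{lem:links}.
Each resulting cycle is kept in a balanced tree, so that $p^*$ can be found in $O(\log n)$ time, and we restrict to the required points.

Between restarts of level $j$, the graph $G-K_j$ only loses edges.
Each loss gives one event with $O(1)$ swaps.
A newly kept edge is inserted into level $j$ before it is removed from $G-K_j$.
At a restart we update $G-K_j$ by the difference between the old and the new $K_j$.
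By Lemma~\ref{lem:hier}, there are $O(\tau_0)$ updates per phase in expectation.
\end{proof}

Using Lemma~\ref{lem:forest} at every level gives $\Ot(\log^2 n)$ amortized time.
Only $\Ot(\log n)$ of it is spent in the levels themselves.

\section{$\Ot(\log^{3/2} n)$ time algorithm}\label{sec:final}

Level $j-1$ already outputs a stream for $\Z_j$, so level $j$ could read its restriction.
This is much cheaper than Lemma~\ref{lem:forest}, provided that we can find $p^*$ quickly.

\begin{lemma}\label{lem:restrict}
Suppose that, besides the required points, each node of a stream is selected independently with probability $1/\log n$.
Then the restriction can be started in $\Ot(1)$ time per current node, and maintained in $\Ot(1)$ time per step and per selected node.
\end{lemma}
\begin{proof}
Cut the cycles at the selected nodes and keep each segment in a balanced tree.
Whp, at every step, each segment and each cycle without a selected node has $O(\log^2 n)$ nodes.
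Finding $p^*$ and executing a step need $O(1)$ tree operations, each taking $O(\log\log n)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b=\lceil\sqrt{\log n}\rceil$.
If $b$ divides $j$, then level $j$ gets its stream from Lemma~\ref{lem:forest}.
Every other level $j$ reads the restriction of the output of level $j-1$, given by Lemma~\ref{lem:restrict}.
The input of a level does not depend on its own random bits or on those of later levels.
Correctness therefore follows from Lemma~\ref{lem:hier}.

Let $p_j$ be the expected number of points of level $j$ between two restarts.
There are $O(\tau_j)$ required points in expectation.
By Lemmas~\ref{lem:links}, \ref{lem:sparsifier} and~\ref{lem:hier}, the output of level $j-1$ has $p_{j-1}+\Ot(\tau_{j-1})$ nodes between two of its own restarts.
Hence
\[
p_j\le O(\tau_j)+\frac{p_{j-1}+\Ot(\tau_{j-1})}{\log n},
\]
and $p_j=O(\tau_j)$ by induction.
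In particular, starting the restrictions costs $\Ot(\tau_0)$ per level in a phase.

Let $x_j$ be the expected number of swaps read by level $j$ in a phase.
If $b$ divides $j$, then $x_j=O(\tau_0)$.
Otherwise level $j$ reads at most one swap for each swap read by level $j-1$.
The link changes of level $j-1$ and the selected nodes add $\Ot(\tau_0)$ more.
Thus $x_j\le x_{j-1}+\Ot(\tau_0)$, and $x_j=\Ot(b\,\tau_0)$ for all $j$.

By Lemmas~\ref{lem:sparsifier} and~\ref{lem:restrict}, each of the $O(\log n)$ levels takes $\Ot(b\,\tau_0)$ expected time per phase.
Lemma~\ref{lem:forest} is used $O(\log n/b)$ times.
A phase therefore takes expected time
\[
\Ot\Bigl(\tau_0\,b\log n+\tau_0\,\frac{\log^2 n}{b}\Bigr)=\Ot(\tau_0\log^{3/2}n).
\]
The values of $\tau_0$ over all phases sum to $O(n+t)$, which completes the proof.
\end{proof}

\section{Conclusion and open problems}

We have shown that fully dynamic 2-edge-connectivity can be solved in $\Ot(\log^{3/2}n)$ amortized expected time.
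We did not reach the $\Omega(\log n)$ lower bound, and the remaining gap has a single cause: the swaps made at one level must be replayed at the following ones.
If the streams $\Z_j$ could be produced with $\Ot(1)$ amortized time and length per level, our algorithm would run in $\Ot(\log n)$ time.

It would also be interesting to combine our update time with fast worst-case queries, to remove the randomization, and to break the $\log^2 n$ barrier for biconnectivity.

\end{document}
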